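\documentclass[11pt,letterpaper]{amsart}
\usepackage{times,amsfonts,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Norm}{Norm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{corD}{Corollary D}
\newtheorem*{thmE}{Theorem E}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\title[Poisson boundary of linear groups]{Poisson boundary of linear groups:\\ a short proof of the Erschler--Frisch theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Erschler and Frisch determined which finitely generated linear groups of positive characteristic carry a simple random walk with non-trivial Poisson boundary, and so solved the Stability Problem for these groups. We give a short proof of this result, of their comparison criterion and reduction to metabelian blocks, and of their sufficient condition for triviality in characteristic $0$. Apart from the classical entropy theory of random walks, the main tools are Pinsker's inequality, induction on the size of the matrices, and one valuation. The comparison criterion is obtained with no entropy assumption on the first measure. An appendix, not used in these proofs, completes the characterisation in characteristic $0$.
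\end{abstract}

\maketitle

\section{Introduction and statement of main results}

If a finitely generated linear group is non-amenable, all its non-degenerate random walks have non-trivial Poisson boundary. If it is amenable, it has a finite index subgroup that is upper-triangular in a suitable basis over the algebraic closure \cite{Tits,Malcev}. In the second case both behaviours occur: simple random walks on $\Z/p\Z\wr\Z^d$ are Liouville exactly when $d\le2$ \cite{KV}. Erschler and Frisch \cite{EF} showed that in characteristic $p$ the three-dimensional lamplighter is the only source of non-trivial boundaries. We reprove the four main results of their paper, keeping their lettering. Terminology is recalled in Section~\ref{sec:facts}.

\begin{thmA}[Comparison criterion]
For $i=1,2$, let $1\to F\to G_i\to K\to1$ be extensions inducing the same action of $K$ on the abelian group $F$, and let $\mu_i$ be probability measures on $G_i$ with a common projection to $K$. Suppose that $\mu_2$ is non-degenerate and has finite entropy. If $f\in F$ acts non-trivially on the boundary of $(G_1,\mu_1)$, then it acts non-trivially on the boundary of $(G_2,\mu_2)$.
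\end{thmA}

In \cite{EF} the measure $\mu_1$ is also required to have finite entropy.

Let $G$ be a group of upper-triangular $m\times m$ matrices over a field $k$, and let $i<j$. A unipotent $h\in G$ \emph{validates} $(i,j)$ if $h_{ij}$ is the only non-zero entry among the $h_{i'j'}$ with $i\le i'<j'\le j$. If such an $h$ exists, the pair is \emph{validating}, and the \emph{block} $B_{ij}$ is the group generated by
\[
\theta=\begin{pmatrix}1&1\\0&1\end{pmatrix}
\qquad\text{and}\qquad
\begin{pmatrix}g_{ii}&0\\0&g_{jj}\end{pmatrix},\quad g\in G.
\]
Given $\mu$ on $G$, a measure on $B_{ij}$ is \emph{associated} if it is non-degenerate, has finite entropy, and gives the diagonal the law that $(g_{ii},g_{jj})$ has under $\mu$.

\begin{thmB}
Let $\mu$ be a non-degenerate measure of finite entropy on an upper-triangular group $G$. Whether a block is Liouville does not depend on the associated measure, and:
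\begin{enumerate}
\item $(G,\mu)$ has non-trivial boundary if and only if some block does;
\item $g\in G$ acts non-trivially on the boundary if and only if some element of its normal closure $\Norm(g)$ validates a pair whose block has non-trivial boundary.
\end{enumerate}
\end{thmB}

\subsection{Metabelian blocks}
In the next three statements, $G$ is finitely generated, $G_0$ is a finite index subgroup realised by upper-triangular matrices over $k$, and blocks are those of $G_0$. Put
\[
\chi_{ij}(g)=g_{ii}/g_{jj},\qquad \Gamma_{ij}=\chi_{ij}(G_0)\subset k^*.
\]
For a finitely generated group $\Gamma\subset k^*$, let $r(\Gamma)$ be its torsion-free rank, and let $d(\Gamma)$ be the transcendence degree, over the prime field, of the field it generates.

\begin{corC}
In characteristic $p$, suppose that no block contains $\Z/p\Z\wr\Z^3$. In characteristic $0$, suppose that no block contains $\Z\wr\Z^3$ and that each block containing $\Z\wr\Z^2$ is isomorphic to it. Then every symmetric measure on $G$ with finite second moment has trivial boundary.
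\end{corC}

\begin{corD}
In characteristic $p$ the following are equivalent:
\begin{enumerate}
\item some block contains $\Z/p\Z\wr\Z^3$;
\item $d(\Gamma_{ij})\ge3$ for some validating pair;
\item some simple random walk on $G$ has non-trivial boundary;
\item every non-degenerate measure of finite entropy on $G$ has non-trivial boundary.
\end{enumerate}
\end{corD}

The number in (2) is the dimension of the block in the sense of \cite{EF}. The characterisation in characteristic $0$ was left there as a conjecture. Erschler, Frisch and Rychnovsky \cite{EFR} settled further cases, and proposed an approach to the rest through a conjecture on ``spaced'' polynomials. The appendix proves the following without that conjecture. To our knowledge it is new.

\begin{thmE}
Let $k$ have characteristic $0$. If some validating pair has $d(\Gamma_{ij})\ge2$ and $r(\Gamma_{ij})\ge3$, then every non-degenerate measure of finite entropy on $G$ has non-trivial boundary. Otherwise every symmetric measure with finite second moment has trivial boundary.
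\end{thmE}

Thus on a finitely generated linear group, over any field, either all simple random walks are Liouville or none is.

\subsection{Relation to earlier work}
We know of no proof of A--D other than that of \cite{EF}. Ours is simpler in three places.

\emph{Comparison.} In \cite[\S4]{EF} a non-trivial action is shown to force linear growth of the $\Delta$-restriction entropy for some finite set $\Delta$. This takes convolution powers, a decomposition along cosets and two truncations. A colouring argument then transfers the growth to the second measure. We use only a two-point set, with the same small mass for both measures. The two entropies are then equal, and the difficult implication follows from Pinsker's inequality.

\emph{Reduction to blocks.} We delete the first or the last row and column and use induction. This replaces the reductions through central series, torsion, primary and cyclic components, and the orders on matrix entries, in \cite[\S\S5--6]{EF}.

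\emph{Non-triviality.} A valuation reduces the question to ordinary transience in $\Z^l$, $l\ge3$. This replaces the module theory, the preorders and the uniform strong transience of \cite[\S\S7, 9 and Appendix]{EF}.

We do not reprove the auxiliary theorems of \cite{EF} on more general extensions, since A--D no longer need them.

Several ideas are borrowed. The entropy in Definition~\ref{def:null} is a two-point version of the $\Delta$-restriction entropy of \cite{E,EF}. Lemma~\ref{lem:main}(2), Lemma~\ref{lem:glue} and the cautiousness argument of Section~\ref{sec:trivial} are adapted from \cite{EF}. Entropy increments are used to control harmonic functions in \cite{EK,BDKY}, and \cite{Gournay} proves invariance of harmonic functions under elements with recurrent centraliser. Our valuation extends the leading monomial arguments of \cite{EF,EFR}; valuations are a classical tool for metabelian groups \cite{BG}.

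\section{Definitions and basic facts}\label{sec:facts}

Groups carrying a random walk are countable, and logarithms are to base $2$. We write $X_n=g_1\cdots g_n$, where the $g_t$ are independent with law $\mu$. The measure is \emph{non-degenerate} if its support generates $G$ as a semigroup. The walk is \emph{simple} if $\mu$ is moreover symmetric and finitely supported.

A function $u$ is \emph{harmonic} if $u(x)=\sum_g u(xg)\mu(g)$. As in \cite{EF}, the Poisson boundary is described by the bounded harmonic functions on the group $\langle\supp\mu\rangle$, and it is this group that acts on it. (So in Theorem A it is understood that $f\in\langle\supp\mu_1\rangle$.) The boundary is trivial, or the walk is \emph{Liouville}, if these functions are constant. An element $g$ acts trivially if they all satisfy $u(gx)=u(x)$ for all $x$. Such elements form a normal subgroup. Abelian groups are Liouville \cite{CD}.

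\begin{thm}[Kaimanovich--Vershik]\label{thm:KV}
Let $\mu$ be non-degenerate with finite entropy. A normal subgroup $N$ acts trivially on the boundary if and only if $H(X_n\mid X_nN)=o(n)$.
\end{thm}

Indeed, by \cite[Theorems 3.1 and 3.2]{KV}, $\lim H(X_n)/n$ is the differential entropy of the Poisson boundary, and a proper equivariant quotient has smaller differential entropy. The boundary of $G/N$ is a quotient of that of $G$, and it is proper exactly when $N$ acts non-trivially.

A \emph{coin} is a uniform random element of $\{0,1\}$, and $I$ denotes mutual information. For a coin $\eps$, a discrete random variable $V$ and a function $\psi$ with $|\psi|\le1$, Pinsker's inequality gives
\begin{equation}\label{eq:pinsker}
\bigl|\E\,(2\eps-1)\psi(V)\bigr|\le2\sqrt{I(\eps;V)}.
\end{equation}

We use two standard changes of measure.

\emph{Enlarging the support.} Put $\hat\mu=\sum_{j\ge0}2^{-j-1}\mu^{*j}$. If $P$ is the Markov operator of $\mu$, that of $\hat\mu$ is $(2-P)^{-1}$, so the bounded harmonic functions are the same. The support of $\hat\mu$ is the monoid generated by $\supp\mu$. The operation commutes with homomorphisms and preserves symmetry, finite entropy and finite second moment.

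\emph{Passing to finite index.} Let $\mu$ be non-degenerate, and let $\tau$ be the first return time to a finite index subgroup. The law of $X_\tau$ is non-degenerate on that subgroup, and is Liouville if and only if $\mu$ is \cite[Lemma 4.2]{Furstenberg}. It inherits symmetry by reversal of paths. Since $\tau$ has an exponential tail, it inherits finite entropy and finite second moment by Wald's identities.

\section{Examples}

Consider the group generated by $\theta$ and the matrices $\operatorname{diag}(\gamma,1)$, $\gamma\in\Gamma$. It is its own block. Below, $x_1,x_2,\dots$ are independent variables.

\begin{exa}[Lamplighters]
For $\Gamma=\langle x_1,\dots,x_l\rangle$ we get $\Z/p\Z\wr\Z^l$ or $\Z\wr\Z^l$. Here $d=r=l$, and simple random walks are Liouville exactly when $l\le2$.
\end{exa}

\begin{exa}[Baumslag groups]
For $\Gamma=\langle x_1,1+x_1,x_2,1+x_2\rangle$ we have $d=2$ and $r=4$. Simple random walks are Liouville in characteristic $p$, as shown in \cite{EF}, but not in characteristic $0$, as shown in \cite{EFR}.
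\end{exa}

\section{The comparison criterion}

We attach to an element of a module an entropy that refers to no extension.

\begin{defn}\label{def:null}
Let $K$ act by automorphisms on an abelian group $F$, written additively. Let $f\in F$, let $\nu$ be a probability measure on $K$, and let $0<\beta<\nu(e)$. Take an i.i.d.\ sequence $\omega=(y_t,\eta_t)_{t\ge1}$ in $K\times\{0,1\}$ such that $y_t$ has law $\nu$, $\mathbb P(\eta_t=1)=\beta$, and $y_t=e$ whenever $\eta_t=1$. These conditions determine the law of $\omega$. With independent coins $\eps_t$, independent of $\omega$, put
\[
Y_t=y_1\cdots y_t,\qquad S_n=\sum_{t=1}^n\eta_t\eps_t\,Y_{t-1}f,\qquad \varphi_n=H(S_n\mid\omega).
\]
We call $f$ \emph{$\nu$-null} if $\varphi_n=o(n)$ for every sufficiently small $\beta$.
\end{defn}

\begin{lem}[Main lemma]\label{lem:main}
Let $F$ as above be a normal subgroup of $G$. Let $\pi\colon G\to K$ be a homomorphism, trivial on $F$, such that conjugation by $g$ acts on $F$ as $\pi(g)$. Let $\mu$ be a probability measure on $G$, let $\nu=\pi_*\mu$, and let $f\in F$. Suppose that $a,fa\in\supp\mu$ for some $a\in\ker\pi$.
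\begin{enumerate}
\item If $f$ is $\nu$-null, then $u(xf)=u(x)$ for all bounded harmonic $u$ and all $x$.
\item If $\mu$ is non-degenerate with finite entropy and $f$ acts trivially on the boundary, then $f$ is $\nu$-null.
\end{enumerate}
\end{lem}

\begin{proof}
For $\beta<\min\{\mu(a),\mu(fa)\}$, write $\mu=\frac\beta2(\delta_a+\delta_{fa})+(1-\beta)\lambda$. Take an i.i.d.\ sequence $\omega'=(g'_t,\eta_t)_{t\ge1}$ whose terms equal $(a,1)$ with probability $\beta$ and otherwise have law $\lambda\otimes\delta_0$. The elements $g_t=f^{\eta_t\eps_t}g'_t$ are independent with law $\mu$, and $\omega=(\pi(g'_t),\eta_t)_{t\ge1}$ is as in Definition~\ref{def:null}. Moving the factors $f$ to the left gives
\[
X_n=S_n\,g'_1\cdots g'_n,\qquad\text{hence}\qquad H(X_n\mid\omega')=\varphi_n\le n.
\]

(1) Since $\omega'$ and $\eps_1$ determine $g_1$, we have $H(X_n\mid\omega',\eps_1)=\varphi_{n-1}$. As $\eps_1$ is independent of $\omega'$,
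\[
I\bigl(\eps_1;(\eta_1,X_n)\bigr)\le I(\eps_1;X_n\mid\omega')=\varphi_n-\varphi_{n-1}.
\]
Let $u$ be harmonic with $|u|\le1$. Harmonicity and \eqref{eq:pinsker} give, for all $n\ge1$,
\[
\tfrac\beta2\,|u(xfa)-u(xa)|=\bigl|\E\,(2\eps_1-1)\,\eta_1\,u(xX_n)\bigr|\le2\sqrt{\varphi_n-\varphi_{n-1}}.
\]
For small $\beta$ we have $\varphi_n=o(n)$, so the right side has infimum $0$. Since $fa=af$ and $xa$ is arbitrary, (1) follows.

(2) The subgroup $N=\Norm(f)$ acts trivially and contains $S_n$. So $\omega'$ determines $X_nN$, and $\varphi_n\le H(X_n\mid X_nN)=o(n)$ by Theorem~\ref{thm:KV}.
\end{proof}

\begin{proof}[Proof of Theorem A]
Replace each $\mu_i$ by $\hat\mu_i$, and let $\nu$ be the common projection. Now $\mu_2$ has full support, and $\Sigma=\supp\mu_1$ is a monoid mapping onto $K$.

Suppose that $f$ acts trivially on the boundary of $(G_2,\mu_2)$. Then so does every $f'$ in the orbit $Kf$, and these elements are $\nu$-null by Lemma~\ref{lem:main}(2) with $a=e$. By Lemma~\ref{lem:main}(1), every bounded $\mu_1$-harmonic function satisfies
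\[
u(fx)=u(x\cdot x^{-1}fx)=u(x),
\]
as required, provided that each $f'\in Kf$ admits $a\in F$ with $a,f'a\in\Sigma$.

If $\mu_1$ is non-degenerate, take $a=e$. In general we must show that $Kf$ lies in the group $D$ of differences of elements of $\Sigma\cap F$. Given $s\in\Sigma$, choose $s'\in\Sigma$ with $ss'\in F$. For $b\in\Sigma\cap F$ we have $sbs^{-1}=(sbs')(ss')^{-1}\in D$, so $D$ is $K$-invariant. Since $s^{-1}=s'(ss')^{-1}$, the monoid $\Sigma D$ is the group $\langle\Sigma\rangle$. Hence $f\in F\cap\Sigma D=D$, and $Kf\subset D$.
\end{proof}

\section{Linear groups}

A subgroup of $k^*$ acts on $k$ by multiplication. Call a measure $\nu$ on it \emph{null} if $1\in k$ is $\nu$-null. Replacing $1$ by any $c\ne0$ multiplies $S_n$ by $c$, and so gives the same notion.

In this section $G$ and $\mu$ are as in Theorem B. Quotients of $G$ carry the projected measure, and $\nu_{ij}=(\chi_{ij})_*\hat\mu$. For $m\ge2$, a \emph{corner matrix} is one that agrees with the identity outside the position $(1,m)$.

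\begin{lem}\label{lem:corner}
A corner matrix $h\ne e$ in $G$ acts trivially on the boundary if and only if $\nu_{1m}$ is null.
\end{lem}

\begin{proof}
The corner matrices in $G$ form an abelian normal subgroup, and conjugation by $g$ multiplies the corner entry by $\chi_{1m}(g)$. Apply Lemma~\ref{lem:main} to $h$ and its conjugates, with the measure $\hat\mu$, $\pi=\chi_{1m}$ and $a=e$.
\end{proof}

\begin{lem}\label{lem:glue}
Let $N$ be normal in $G$, let $\pi_1,\dots,\pi_l$ be homomorphisms defined on $G$, and let $Z=\bigcap_s\ker\pi_s$. Suppose that $N\cap Z$ acts trivially on the boundary of $G$, and each $\pi_s(N)$ acts trivially on that of $\pi_s(G)$. Then $N$ acts trivially on the boundary of $G$.
\end{lem}

\begin{proof}
The coset $X_nN$ and the elements $\pi_s(X_n)$ determine $X_n(N\cap Z)$. Therefore
\[
H(X_n\mid X_nN)\le H\bigl(X_n\mid X_n(N\cap Z)\bigr)+\sum_sH\bigl(\pi_s(X_n)\mid\pi_s(X_nN)\bigr).
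\]
Now apply Theorem~\ref{thm:KV} to each term.
\end{proof}

\begin{thm}\label{thm:linear}
A normal subgroup $N$ of $G$ acts trivially on the boundary if and only if $\nu_{ij}$ is null for every pair $(i,j)$ validated by an element of $N$.
\end{thm}

\begin{proof}
Let $\pi_{ij}$ be the homomorphism that keeps the rows and columns $i,\dots,j$. If $h$ validates $(i,j)$, then $\pi_{ij}(h)$ is a non-trivial corner matrix. If $h$ acts trivially, so does $\pi_{ij}(h)$, because harmonic functions lift from quotients. Then $\nu_{ij}$ is null by Lemma~\ref{lem:corner}.

For the converse, apply Lemma~\ref{lem:glue} to the projection to the diagonal, whose image is abelian. This reduces the claim to the case where $N$ is unipotent. In that case we use induction on $m$, starting from $m=1$, where $N$ is trivial. An element of $N$ whose image under $\pi_{1,m-1}$ or $\pi_{2,m}$ validates a pair validates the same pair itself. So both images of $N$ act trivially, by induction. The common kernel $Z$ of these two maps consists of corner matrices. Each non-trivial element of $N\cap Z$ validates $(1,m)$, and hence acts trivially by Lemma~\ref{lem:corner}. Lemma~\ref{lem:glue} completes the induction.
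\end{proof}

\begin{proof}[Proof of Theorem B]
Associated measures exist: multiply a random diagonal matrix of the prescribed law by an independent uniform choice among $e,\theta,\theta^{-1}$. Fix any associated measure. Since $B_{ij}/\Norm(\theta)$ is abelian, the block is Liouville if and only if $\theta$ acts trivially. By Lemma~\ref{lem:corner}, applied to the block, this means that $\nu_{ij}$ is null, whichever measure was chosen. Now take $N=G$ and $N=\Norm(g)$ in Theorem~\ref{thm:linear}.
\end{proof}

\section{Cautiousness and triviality of the boundary}\label{sec:trivial}

It remains to decide which measures on a finitely generated group $\Gamma\subset k^*$ are null. We use the notation of Definition~\ref{def:null} with $f=1$. Let $\Phi_n(\omega)$ be the entropy of $S_n$ for a fixed $\omega$, so that $\varphi_n=\E\Phi_n$. Splitting the sum at time $n$ shows that $\Phi_n$ is subadditive over the shift of $\omega$. By Kingman's theorem,
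\begin{equation}\label{eq:kingman}
\Phi_n/n\longrightarrow\varphi:=\lim\varphi_n/n\quad\text{almost surely.}
\end{equation}

In characteristic $p$, call $\Gamma$ \emph{thin} if $d(\Gamma)\le2$. In characteristic $0$, call it thin if $d(\Gamma)\le1$ or $r(\Gamma)\le2$.

\begin{prop}\label{prop:thin}
If $\Gamma$ is thin, then every symmetric measure $\nu$ on $\Gamma$ with finite second moment and $\nu(1)>0$ is null.
\end{prop}

\begin{proof}
Fix a finite symmetric generating set $T\ni1$ and $\delta>0$. Put $R=\lceil\delta\sqrt n\rceil$, and let $\sigma_n$ be the number of elements of $k$ that are sums of at most $n$ elements of $T^R$. By Donsker's theorem, $Y_0,\dots,Y_n$ all lie in $T^R$ with probability bounded away from $0$ as $n\to\infty$. On this event $\Phi_n\le\log\sigma_n$. So \eqref{eq:kingman} gives $\varphi\le\limsup\frac1n\log\sigma_n$. We show that this bound tends to $0$ with $\delta$. The constants below are independent of $n$ and $\delta$.

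If $r(\Gamma)\le2$, this follows from $|T^R|\le CR^2$ and $\sigma_n\le\binom{n+|T^R|}{n}$.

Otherwise let $L$ be the field generated by $\Gamma$, and $A$ the polynomial ring over $\Z/p\Z$ or $\Z$ on a transcendence basis of $L$. Fix a basis of $L$ over the fraction field of $A$ that contains $1$; it is finite. Choose $q\in A\setminus\{0\}$ so that multiplication by each $q\gamma$, $\gamma\in T$, has its matrix entries in $A$. For $\gamma\in T^R$, the coordinates of $q^R\gamma$ are then polynomials of degree at most $CR$ in $d=d(\Gamma)$ variables. In characteristic $0$ their coefficients have modulus at most $C^R$. Counting polynomials gives
\[
\log\sigma_n\le
\begin{cases}C'R^d&\text{in characteristic }p,\\ C'R^d(R+\log n)&\text{in characteristic }0.\end{cases}
\]
As $d\le2$ in the first case and $d\le1$ in the second, $\log\sigma_n\le C'\delta^2n+o(n)$.
\end{proof}

\section{Non-triviality of the boundary}

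\subsection{A criterion}

\begin{prop}\label{prop:val}
If $d(\Gamma)\ge3$, then no measure of full support on $\Gamma$ is null.
\end{prop}

\begin{proof}
Choose $x_1,x_2,x_3\in\Gamma$ algebraically independent over the prime field $k_0$. Sending a polynomial to its lexicographically least exponent defines a valuation on $k_0(x_1,x_2,x_3)$ with value group $\Z^3$. Valuations extend to every field extension (Chevalley's theorem, \cite[\S3.1]{EP}); let $v$ be an extension to $k$. As $v$ is trivial on $k_0$, non-zero elements with distinct valuations are linearly independent over $k_0$.

The group $v(\Gamma)$ is finitely generated, torsion-free and contains $\Z^3$. So $v(Y_t)$ is a random walk of full support on some $\Z^l$ with $l\ge3$. Every such walk is transient \cite[\S8]{Spitzer}; let $c>0$ be its probability of never returning.

Let $J$ be the set of $t\le n$ such that $\eta_t=1$ and $v(Y_{t-1})$ differs from $v(Y_0),\dots,v(Y_{t-2})$. Reversing the increments shows that the second condition has probability at least $c$, and it is independent of $\eta_t$. The elements $Y_{t-1}$, $t\in J$, are linearly independent. Hence, given $\omega$ and the other coins, $S_n$ determines the coins indexed by $J$. Thus $\varphi_n\ge\E|J|\ge\beta cn$.
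\end{proof}

\subsection{Applications to linear groups}
Let $G$ and $G_0$ be as in Corollaries C and D.

\begin{thm}\label{thm:final}
\begin{enumerate}
\item If $\Gamma_{ij}$ is thin for every validating pair, then every symmetric measure on $G$ with finite second moment is Liouville.
\item If $d(\Gamma_{ij})\ge3$ for some validating pair, then no non-degenerate measure of finite entropy on $G$ is Liouville.
\end{enumerate}
\end{thm}

\begin{proof}
On a finitely generated group, finite second moment implies finite entropy. Pass to $G_0$, and combine Theorem~\ref{thm:linear} for $N=G_0$ with Proposition~\ref{prop:thin} or Proposition~\ref{prop:val}. If in (1) the support generates a proper subgroup $G'$, pass from $G'$ to $G'\cap G_0$ instead. Its validating pairs are among those of $G_0$, and Proposition~\ref{prop:thin} does not require the support to generate $\Gamma_{ij}$.
\end{proof}

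\begin{lem}\label{lem:wreath}
Let $C=\Z/p\Z$ or $\Z$, according to the characteristic, and let $l\ge1$. A block $B_{ij}$ contains $C\wr\Z^l$ if and only if $d(\Gamma_{ij})\ge l$.
\end{lem}

\begin{proof}
If $l$ diagonal matrices have algebraically independent ratios of diagonal entries, then together with $\theta$ they generate $C\wr\Z^l$. Conversely, write
\[
C\wr\Z^l=C[z_1^{\pm1},\dots,z_l^{\pm1}]\rtimes\langle z_1,\dots,z_l\rangle.
\]
The element $z_1-1$ of the first factor is a commutator, and no non-zero polynomial annihilates it. Inside a block it is therefore unipotent, and each $z_s$ acts on it as multiplication by an element of $\Gamma_{ij}$. These $l$ elements must be algebraically independent.
\end{proof}

\begin{proof}[Proof of Corollary C]
By Lemma~\ref{lem:wreath}, $d(\Gamma_{ij})\le2$ for every validating pair. If the characteristic is $0$ and $d(\Gamma_{ij})=2$, the same lemma and the hypothesis give $B_{ij}\cong\Z\wr\Z^2$. Then $\Gamma_{ij}\cong\Z^2$, since it is the quotient of $B_{ij}$ by the centraliser of the commutator subgroup. So Theorem~\ref{thm:final}(1) applies.
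\end{proof}

\begin{proof}[Proof of Corollary D]
Lemma~\ref{lem:wreath} gives (1)$\Leftrightarrow$(2). Theorem~\ref{thm:final} gives (3)$\Rightarrow$(2)$\Rightarrow$(4), and (4)$\Rightarrow$(3) is clear.
\end{proof}

\appendix
\section{The remaining case in characteristic zero}

Nothing above depends on this appendix. By Theorem~\ref{thm:final} and its proof, Theorem E follows from the next statement.

\begin{prop}\label{prop:zero}
In characteristic $0$, if $d(\Gamma)=2$ and $r(\Gamma)\ge3$, then no measure of full support on $\Gamma$ is null.
\end{prop}

For a finite family $A=(a_s)$ in $\Gamma$, with repetitions allowed, put $\rho(A)=H(\sum_s\eps_sa_s)$. The function $\rho$ is invariant under multiplication by $\Gamma$, and adding one element raises it by an amount in $[0,1]$. It is also submodular, an observation going back to \cite{KV}:
\begin{equation}\label{eq:sub}
\rho(B\sqcup A_1\sqcup\dots\sqcup A_l)-\rho(B)\le\sum_s\bigl(\rho(B\sqcup A_s)-\rho(B)\bigr).
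\end{equation}
This follows from $I(W;U+V+W)\le I(W;U+W)$ for independent $U,V,W$.

Choose multiplicatively independent $x_1,x_2,x_3\in\Gamma$ with $x_1,x_2$ algebraically independent. Write $x^\alpha$, $\alpha\in\Z^3$, for their monomials.

\begin{lem}\label{lem:mahler}
There is $c>0$ such that $\rho\bigl((x^\alpha)_{\alpha\in\Omega}\bigr)\ge c|\Omega|$ for every finite $\Omega\subset\Z^3$.
\end{lem}

In one variable such entropies are compared with the Mahler measure in \cite{BV}. The character constructed below is a one-sided analogue of the homoclinic points used in \cite{LS}. It comes from Szeg\H{o}'s inequality on a half-space, as in \cite{HL}.

\begin{proof}
Order $\Z^3$ lexicographically. For a real Laurent polynomial $U$, let $M(U)=2^{\int\log|U|}$ be its Mahler measure, where the integral is the mean over the unit torus. It is multiplicative and at most the $\ell^2$-norm $\|U\|$ of the coefficients. By Jensen's formula, applied in one variable after another, it is at least the modulus of the lowest coefficient.

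By Gauss's lemma, the integer Laurent polynomials vanishing at $x=(x_1,x_2,x_3)$ form a principal ideal $(P)\ne0$. Normalise $P$ to have lowest exponent $0$. An integer polynomial of Mahler measure $1$ is, up to sign, a monomial times a product of cyclotomic polynomials evaluated at non-constant monomials \cite{Boyd}. No $x^\alpha$ with $\alpha\ne0$ is a root of unity, so $M(P)>1$.

Let $\Lambda=\{\alpha\ge0\}$. If $U$ is real and supported in $\Lambda$, its constant term satisfies
\[
|U_0|\le M(U)\le\|PU\|/M(P).
\]
By the Riesz theorem there is a real $w\in\ell^2(\Lambda)$ with $0<\|w\|<1$ and $\langle w,PU\rangle=U_0$ for all such $U$. An integer polynomial $V$ supported in $\Lambda$ and vanishing at $x$ equals $PU$ with $U$ integer and supported in $\Lambda$, so $\langle w,V\rangle\in\Z$. Hence
\[
\psi(V(x))=e^{2\pi i\langle w,V\rangle}
\]
defines a character of the additive group generated by the $x^\alpha$, $\alpha\ge0$.

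Only finitely many $|w_\alpha|$ equal $\frac12$. So we can choose $\alpha_0$ with $w_{\alpha_0}\ne0$ and $|w_\alpha|\ne\frac12$ for all $\alpha>\alpha_0$. Then $\psi(x^{\alpha_0})\ne1$ and $\kappa=\prod_{\alpha>\alpha_0}|\cos\pi w_\alpha|>0$. Any finite sum $S=\sum\eps_\alpha x^\alpha$ over distinct exponents $\alpha>\alpha_0$ has $|\E\psi(S)|\ge\kappa$. For a further coin $\eps$, inequality \eqref{eq:pinsker} gives
\[
H(S+\eps x^{\alpha_0})-H(S)=I(\eps;S+\eps x^{\alpha_0})\ge c:=\tfrac1{16}\kappa^2|\psi(x^{\alpha_0})-1|^2.
\]
By invariance, adding an exponent smaller than all those present always raises $\rho$ by at least $c$. Add the elements of $\Omega$ in decreasing order.
\end{proof}

The group $\langle x_1,x_2,x_3\rangle$ may have infinite index in $\Gamma$, so the bound still has to be transferred to trajectories in $\Gamma$.

\begin{lem}\label{lem:scales}
A random walk $Z_t$ of full support on $\Gamma$, with $Z_0=1$, satisfies $\limsup\frac1n\E\rho(Z_0,\dots,Z_n)>0$.
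\end{lem}

\begin{proof}
The step law $\lambda$ dominates a multiple of each $\delta_1+\delta_{x_s}$. The usual estimate for a shifted binomial law therefore gives a constant $C$ with
\begin{equation}\label{eq:tv}
\|x^\alpha\lambda^{*t}-\lambda^{*t}\|_1\le C\|\alpha\|_\infty/\sqrt t.
\end{equation}
Fix an integer $T\ge4(C+1)/c$. For $j\ge0$ put $T_j=2^jT$ and $D_j=T_0\cdots T_{j-1}$, with $D_0=1$, and set
\[
n_j=D_j^5,\qquad t_j=D_{j+1}^4T_j^2,\qquad Q_j=\bigl\{x^\alpha:\alpha\in D_j^2\,\{0,\dots,T_j^2-1\}^3\bigr\}.
\]
Let $J_0=\{0\}$. Let $J_{j+1}$ consist of $T_j^5$ translates of $J_j$, the first equal to $J_j$ and each later one beginning $t_j$ steps after the previous one ends. Then
\[
|J_j|=n_j,\qquad \frac{\max J_j}{n_j}\le\sum_{s\ge0}\frac{t_s}{n_s}=\sum_{s\ge0}\frac{T_s^6}{D_s}<\infty.
\]
So it suffices to prove that the family $A_j=(Z_t)_{t\in J_j}$ has $\E\rho(A_j)\ge cn_j/2$.

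For families $Q$ and $A$, let $QA$ be the family of all $|Q||A|$ products. Put $e_j(Q)=\E\rho(QA_j)/(|Q|n_j)$. We claim that, for every non-empty finite family $Q$,
\begin{equation}\label{eq:step}
e_{j+1}(Q)\ge e_j(Q_jQ)-(C+1)/T_j.
\end{equation}
Build $QA_{j+1}$ by adding its $T_j^5$ pieces in order, and let $B$ be the part already built. The next piece is $yWQA$, where $y$ is the last position of the walk used so far, $W$ has law $\lambda^{*t_j}$, $A$ has the law of $A_j$, and $(B,y)$, $W$, $A$ are independent. By invariance of $\rho$, the first piece may be treated in the same way, with $B$ empty. Put
\[
\Delta(z)=\rho(B\sqcup yzQA)-\rho(B)\in[0,|Q|n_j].
\]
By \eqref{eq:tv}, $\E\Delta(W)\ge\E\Delta(qW)-C|Q|n_j/T_j$ for each $q\in Q_j$. By \eqref{eq:sub},
\[
\sum_{q\in Q_j}\Delta(qW)\ge\rho(B\sqcup yWQ_jQA)-\rho(B)\ge\rho(Q_jQA)-T_j^5|Q|n_j.
\]
Average over the $T_j^6$ elements of $Q_j$. This shows that $\E\Delta(W)/(|Q|n_j)$ is at least the right side of \eqref{eq:step}. Averaging over the pieces proves the claim.

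The family $Q_0\cdots Q_{j-1}$ consists of distinct monomials, by uniqueness of mixed radix expansions. Iterating \eqref{eq:step} and using Lemma~\ref{lem:mahler}, we get
\[
e_j(\{1\})\ge e_0(Q_0\cdots Q_{j-1})-2(C+1)/T\ge c/2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:zero}]
Let $\tau_0<\tau_1<\cdots$ be the times with $\eta_t=1$. Then $Z_n=Y_{\tau_n}/Y_{\tau_0}$ is a random walk of full support on $\Gamma$, and $\rho(Z_0,\dots,Z_n)=\Phi_{\tau_n}$. By \eqref{eq:kingman} and the law of large numbers, $\rho(Z_0,\dots,Z_n)/n\to\varphi/\beta$ almost surely and boundedly. Lemma~\ref{lem:scales} gives $\varphi>0$ for every $\beta$.
\end{proof}

\begin{rem}
Theorem E answers \cite[Question 1]{EF} positively when blocks are taken modulo scalar matrices. Indeed, choose $G_0$ with all $\Gamma_{ij}$ torsion-free; then a block with $d=r=2$ is $\Z\wr\Z^2$ modulo scalars. The proviso is needed, because adjoining the scalar matrix $2$ to $\Z\wr\Z^2$ changes the block but not the boundary.
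\end{rem}

\end{document}
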